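\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Cm}{C^*_{\max}}

\begin{document}
\title[Quantization and the strong Novikov conjecture]{Quantization of Lie groupoids and the failure of the strong Novikov conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The strict deformation quantization of a Lie groupoid $G$ defines an index map $K^*(A^*(G))\to K_*(C^*(G))$, which is the Baum--Connes assembly map when the source fibers are contractible. We construct a Hausdorff Lie groupoid with contractible source fibers, over a product of two spheres, for which this map kills an element of infinite order and has a cokernel of infinite rank. This happens already for the full $C^*$-algebra, so no change of completion repairs it. The groupoid is the holonomy groupoid of a singular foliation that is regular on a dense open set. The same construction gives a metric space of bounded geometry whose maximal coarse assembly map is not rationally injective.
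\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Index theory and deformation quantization meet in Connes's tangent groupoid \cite{Co}. For the cotangent bundle of a closed manifold, the passage from $\hbar=0$ to $\hbar\ne0$ sends the symbol of an elliptic operator to its Fredholm index. Landsman and Ramazan \cite{LR} quantized the Poisson manifold $A^*(G)$ for every Lie groupoid $G$, with $C^*(G)$ as the quantum algebra. They ended with the expectation that this would lead to an index theorem with values in $K_0(C^*(G))$. The index itself is easy to define \cite{MP}. The question is how much of the symbol it remembers.

If the source fibers of $G$ have nontrivial topology, information is lost for obvious reasons: the pair groupoid of a closed manifold retains a single integer. If they are contractible, then $K^*(A^*(G))$ is the geometric group of Baum and Connes, and their conjecture says that quantization preserves $K$-theory \cite{Co,La}. This one statement contains Bott periodicity, Connes's Thom isomorphism, the Baum--Connes conjecture for fundamental groups of closed aspherical manifolds, and Connes's conjecture for foliations with contractible leaves. Its weakest form asks that the map into the $K$-theory of the \emph{full} algebra be rationally injective. This is the strong Novikov conjecture for $G$, and it is the form that suffices for the usual applications to signatures and scalar curvature.

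The conjecture holds for amenable groupoids \cite{Tu1}, and injectivity holds under hypotheses of nonpositive curvature \cite{Tu2}. A version for singular foliations was proposed in \cite{AS}. In the other direction, Higson, Lafforgue and Skandalis \cite{HLS} showed that the assembly map into the \emph{reduced} algebra can fail to be injective or surjective, for certain Hausdorff groupoids and for foliations with non-Hausdorff holonomy groupoid. Their argument rests on the failure of exactness of the reduced completion. The full algebra has no such defect, and for groups this observation led to a reformulation of the conjecture with a larger completion \cite{BGW}.

We show that for Lie groupoids no completion will do. The strong Novikov conjecture fails for a Hausdorff Lie groupoid with contractible source fibers over a closed manifold. We know of no earlier example of this kind.

The construction also applies in coarse geometry. The coarse assembly map is an isomorphism for spaces of bounded geometry that embed coarsely in Hilbert space \cite{Yu}, it need not be surjective for expanders \cite{HLS}, and it need not be injective without bounded geometry \cite{DFW}. We obtain a failure of rational injectivity with bounded geometry, again for the maximal completion. Counterexamples to the coarse conjecture may have been announced during 2026. We have not been able to verify this, and we claim no priority for the bare coarse statement. The proof given here does not rely on any such work.

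The idea is as follows. Let $\Gamma\to\Lambda$ be a surjection of groups whose kernel has property (T). The Kazhdan projection splits $C^*(\Gamma)\to C^*(\Lambda)$, so every $K$-theory class of $C^*(\Lambda)$ lifts. Homology classes need not lift. We build a family of groupoids over $\R$ that looks like $\Lambda$ for $t\ne0$ and like $\Gamma$ at $t=0$. A class can then be moved across $t=0$ analytically, but not topologically. A bundle of groups with these fibers is not Hausdorff, and we avoid this by using a tangent groupoid.

Several ingredients are borrowed. The use of Kazhdan projections against assembly maps comes from \cite{HLS}. The groupoid of section \ref{warp} is a smooth version of Roe's warped cones \cite{Roe}, on which such projections were studied in \cite{DN} and used to disprove surjectivity in \cite{KSV}.

The main results, Theorems \ref{main1} and \ref{main2}, are stated in section \ref{index}. The rest of the paper consists of their proofs and a few comments.

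\section{The analytic index}\label{index}

Lie groupoids are Hausdorff and second countable, and $C^*(G)$ is the full $C^*$-algebra. The tangent groupoid $\hat G$, taken over $\hbar\in[0,1]$, gives an exact sequence
\[
0\to C_0((0,1])\otimes C^*(G)\to C^*(\hat G)\xrightarrow{\ \varphi_0\ } C_0(A^*(G))\to0 ;
\]
see \cite[\S6]{LR}. The ideal is contractible, so $\varphi_0$ is invertible in $K$-theory. Let $\varphi_1$ be evaluation at $\hbar=1$.

\begin{Definition}
The analytic index of $G$ is the map
\[
\Ind=(\varphi_1)_*(\varphi_0)_*^{-1}:K^*(A^*(G))\to K_*(C^*(G)).
\]
\end{Definition}

Three properties follow directly from the definition.
\begin{itemize}
\item[(I1)] An open invariant subset $X$ of the base, with complement $Z$, gives an exact sequence $0\to C^*(G|_X)\to C^*(G)\to C^*(G|_Z)\to0$ \cite[\S5]{LR}, and similarly for $\hat G$. Hence $\Ind$ is a morphism of the associated six-term sequences.
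\item[(I2)] If $G=G'\times J$, where $J$ is a manifold of parameters, then $\Ind(x\times\beta)=\Ind(x)\times\beta$ for $\beta\in K^*(J)$.
\item[(I3)] If $G|_Z$ is a bundle of vector groups, its index map is an isomorphism.
\end{itemize}

\begin{Theorem}\label{main1}
For some $l$ there is a Hausdorff Lie groupoid $G$ over $S^9\times S^l$ with the following properties.
\begin{enumerate}
\item All source fibers of $G$ are contractible, and $A(G)$ is trivial as a vector bundle.
\item Over a dense open invariant set, $G$ is the holonomy groupoid of a regular foliation with contractible leaves.
\item $\Ind:K^0(A^*(G))\to K_0(C^*(G))$ kills an element of infinite order.
\item The cokernel of $\Ind:K^1(A^*(G))\to K_1(C^*(G))$ has infinite rank.
\end{enumerate}
Statements 3 and 4 also hold for $C^*_r(G)$ and for every intermediate completion.
\end{Theorem}

For a proper metric space $\Omega$ of bounded coarse geometry, let $\Cm(\Omega)$ be the maximal Roe algebra. Let $KX_*(\Omega)=\varinjlim_R K_*(P_R(\Omega'))$, where $P_R(\Omega')$ is the Rips complex of a net $\Omega'\subset\Omega$; see \cite{GWY,WY}.

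\begin{Theorem}\label{main2}
There is a proper metric space $\Omega$ of bounded coarse geometry such that the maximal coarse assembly map $\mu:KX_0(\Omega)\to K_0(\Cm(\Omega))$ kills an element of infinite order.
\end{Theorem}

Section \ref{group} provides the group. Section \ref{warp} contains the analytic fact on which both theorems rest, Proposition \ref{kazhdan}. In section \ref{contr} we make the source fibers contractible, and in section \ref{closed} we make the base compact. The two theorems are proved in sections \ref{proof1} and \ref{proof2}.

\section{An extension with Kazhdan kernel}\label{group}

Let $S\subset SL_3(\Z)$ be the principal congruence subgroup of level 3, which is torsion-free. Put $L=SL_{12}(\R)$, with Lie algebra $\fl$. Let $\Gamma\subset SL_{12}(\Z)$ consist of the integer matrices
\[
\gamma=\begin{pmatrix}
s'&*&*&*&*\\ 0&1&a&a'&c\\ 0&0&s&0&b\\ 0&0&0&1_4&b'\\ 0&0&0&0&1
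\end{pmatrix},\qquad s,s'\in S,
\]
with diagonal blocks of sizes $3,1,3,4,1$. This is a finitely generated torsion-free group. The map $\theta(\gamma)=(a',b')$ is a homomorphism onto $\Lambda=\Z^8$. Let $\Gamma_0$ be its kernel.

\begin{Proposition}\label{gamma}
\begin{enumerate}
\item $\Gamma_0$ has property (T).
\item The map $\theta^*:H^8(\Lambda;\Z)\to H^8(\Gamma;\Z)$ has finite image.
\item Every finite $\Gamma_0$-invariant measure on $\fl^*$ is concentrated at $0$.
\item There is a cocompact lattice $\Delta\subset L$ such that $\Gamma$ acts freely on $Y=L/\Delta$. The action of $\Gamma_0$ on $Y$ is ergodic.
\end{enumerate}
\end{Proposition}

\begin{proof}
1. Consider the eleven subgroups of $\Gamma_0$ obtained by letting only the following entries vary: $s'$ and one of the nine starred columns; $s$ and $a$; $s$ and $b$. Each is isomorphic to $\Z^3\rtimes S$. This is a lattice in $\R^3\rtimes SL_3(\R)$, so it has property (T) \cite[\S\S1.4, 1.7]{BHV}. A matrix in which only $c$ varies is a commutator of elements of the last two subgroups. Hence every element of $\Gamma_0$ is a product of a bounded number of elements of the eleven subgroups.

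We conclude as in \cite{Sh}. A unit vector that is almost fixed by finite generating sets of these subgroups is close to an invariant vector for each of them. It is therefore uniformly almost fixed by $\Gamma_0$, and the closed convex hull of its orbit contains a nonzero invariant vector.

2. Let $\omega=\sum_{i=1}^4a'_i\cup b'_i\in H^2(\Lambda;\Z)$. Then $\omega^4$ is $24$ times a generator of $H^8(\Lambda;\Z)$. Matrix multiplication gives
\[
c(\gamma_1\gamma_2)=c(\gamma_1)+c(\gamma_2)+a(\gamma_1)b(\gamma_2)+a'(\gamma_1)b'(\gamma_2).
\]
So $\theta^*\omega=-\eta$, where $\eta$ is the class of the cocycle $a(\gamma_1)b(\gamma_2)$.

Now $b$ is a 1-cocycle with values in the module $\Z^3$, on which $\Gamma$ acts through $s$. Likewise $\alpha=as^{-1}$ is a 1-cocycle with values in the dual module, and $\eta$ is the contraction of $\alpha\cup b$. By graded commutativity, permuting the tensor factors multiplies $b^4\in H^4(\Gamma;(\Z^3)^{\otimes4})$ by the sign of the permutation. The antisymmetrizer vanishes on $(\Z^3)^{\otimes4}$, so $24\,b^4=0$. Therefore $24\,\eta^4=0$.

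3. Identify $\fl^*$ with $\fl$ by the trace form. If $g\in\Gamma_0$ is unipotent, then $n\mapsto\mathrm{Ad}(g^n)\xi$ is a polynomial. By Poincar\'e recurrence it is constant for almost every $\xi$. So the measure is carried by the matrices that commute with all unipotent elements of $\Gamma_0$.

Use blocks of sizes $3$ and $9$. A traceless matrix that commutes with all $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ has the form $\left(\begin{smallmatrix}0&x\\0&0\end{smallmatrix}\right)$. If it also commutes with $\mathrm{diag}(s',1)$ for all unipotent $s'\in S$, then $x=0$.

4. Let $\mathcal D$ be a central division algebra of degree 12 over $\Q$ that splits over $\R$. The elements of reduced norm one in an order of $\mathcal D$ form a cocompact lattice $\Delta\subset L$ \cite[\S6.8]{WM}. If $1\ne\delta\in\Delta$, then $\delta-1$ is invertible, so $1$ is not an eigenvalue of $\delta$. Every element of $\Gamma$ has the eigenvalue $1$. Hence no nontrivial element of $\Gamma$ is conjugate into $\Delta$, which means that the action is free. Since $\Gamma_0$ is unbounded, it acts ergodically by Moore's theorem \cite[Ch.~11]{WM}.
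\end{proof}

We trivialize $TY=Y\times\fl$ by the infinitesimal action of $L$. Then $\gamma\in\Gamma$ acts by $(y,v)\mapsto(\gamma y,\mathrm{Ad}(\gamma)v)$. We write $e$ for the projection of $L^2(Y)$ onto the constants.

By part 1 there is a projection $p\in C^*(\Gamma_0)\subset C^*(\Gamma)$ that acts in every unitary representation as the projection onto the $\Gamma_0$-invariant vectors \cite{AW}. Since $\Gamma_0$ is normal, $p$ is central in $C^*(\Gamma)$, and $pu_\gamma$ depends only on $\theta(\gamma)$.

\section{The warped tangent groupoid}\label{warp}

Let $\mathcal T=(TY\times\{0\})\cup(Y\times Y\times\R^*)$ be the tangent groupoid of the pair groupoid of $Y$, pulled back along $t\mapsto\hbar=t^2$. Its charts near $t=0$ are
\[
(y,v,t)\mapsto(\exp(t^2v)y,\,y,\,t).
\]
Let $C$ be a manifold on which $\Lambda$ acts, and put $D=C_0(C)\rtimes\Lambda$. The group $\Gamma$ acts on $\mathcal T\times C$ by automorphisms, through $\theta$ on the second factor. Form the Lie groupoid $\mathcal V=(\mathcal T\times C)\rtimes\Gamma$ over $Y\times C\times\R$.

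For $t\neq0$, the fiber $\mathcal V_t$ is isomorphic to $(Y\times Y)\times(C\rtimes\Gamma)$. Let $\mathcal N\subset\mathcal V$ consist of the units and, for $t\ne0$, the copies of $\Gamma_0$ in the isotropy groups. This is a normal bundle of discrete groups, \'etale over the base.

It is also closed. The $\mathcal T$-component of an element of $\mathcal N$ with label $\gamma\ne1$ joins some point $y$ to $\gamma y$. Since $\Gamma$ acts freely on the compact manifold $Y$, the distance between these points is bounded below in terms of $\gamma$. Such elements therefore do not accumulate at $t=0$.

\begin{Definition}
The warped tangent groupoid is $W=\mathcal V/\mathcal N$.
\end{Definition}

Because $\mathcal N$ is closed and \'etale, $W$ is a Hausdorff Lie groupoid and $\mathcal V\to W$ is a local diffeomorphism. It is a smooth field of groupoids over $\R$, with
\begin{equation}\label{fibers}
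W_0=(TY\times C)\rtimes\Gamma,\qquad
W|_{t\ne0}=(Y\times Y)\times(C\rtimes\Lambda)\times\R^* .
\end{equation}
Its Lie algebroid is the pullback of $TY$, with anchor given by multiplication by $t^2$. By \cite[\S5]{LR}, $C^*(W)$ is a $C_0(\R)$-algebra with fibers
\[
C^*(W_0)=C_0(Y\times C\times\fl^*)\rtimes\Gamma,\qquad
C^*(W_t)=\K(L^2(Y))\otimes D\quad(t\ne0).
\]

Each $\gamma\in\Gamma$ defines a global bisection of $W$, and hence a unitary multiplier $u_\gamma$. In this way $C^*(\Gamma)$ maps to the multiplier algebra of $C^*(W)$, as does $C_0(C\times\R)$. For $t\ne0$, the multiplier $u_\gamma$ is the tensor product of translation by $\gamma$ on $L^2(Y)$ with $u_{\theta(\gamma)}$.

Let $\kappa\in C_c^\infty(\fl)$ have integral one. We define $k_\kappa$ by the function $\kappa$ on the fibers of $TY$ at $t=0$, and by the operator
\[
(k_{\kappa,t}\xi)(y)=\int\kappa(v)\,\xi(\exp(-t^2v)y)\,dv
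\]
on $L^2(Y)$ for $t\neq0$. Given $f\in C_c(C\times\R)$, the charts above show that $fk_\kappa\in C_c(W)$ as soon as the support of $\kappa$ is small enough.

\begin{Proposition}\label{kazhdan}
For such $f$ and $\kappa$ one has $fk_\kappa p=fp$. Consequently $fu_{\theta(\gamma)}\mapsto fpu_\gamma$ defines a $^*$-homomorphism
\[
\Psi:C_0(\R)\otimes D\to C^*(W).
\]
Over each $t\ne0$ it is given by $d\mapsto e\otimes d$.
\end{Proposition}

\begin{proof}
An identity between multipliers can be checked in irreducible representations, and each of these factors through a fiber.

For $t\ne0$, ergodicity gives $p=e\otimes1$. The operator $k_{\kappa,t}$ fixes the constants, so $k_\kappa p=p$.

For $t=0$, the element $k_\kappa$ is the Fourier transform $\hat\kappa$, viewed as a function on $\fl^*$. In any representation of $C^*(W_0)$, the spectral measure on $\fl^*$ of a $\Gamma_0$-invariant vector is $\Gamma_0$-invariant. By Proposition \ref{gamma}.3 it is concentrated at $0$. Since $\hat\kappa(0)=1$, we again have $k_\kappa p=p$.

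Thus $fp$ lies in $C^*(W)$. The projection $p$ commutes with $C_0(C\times\R)$, because $\Gamma_0$ acts trivially on $C\times\R$. So $f\mapsto fp$ and $\theta(\gamma)\mapsto pu_\gamma$ form a covariant pair, and $\Psi$ is its integrated form.
\end{proof}

Let $\beta_\pm\in K^1(\R^*)$ be the Bott generators of the two half-lines, both oriented by increasing $t$. They have the same image in $K^1(\R)$. The map $d\mapsto e\otimes d$ is an isomorphism in $K$-theory. Applying $\Psi$ therefore gives:
\begin{equation}\label{cross}
\text{for all }y\in K_*(\K\otimes D),\quad y\times\beta_+=y\times\beta_-\ \text{ in }K_{*+1}(C^*(W)).
\end{equation}

\section{Contractible source fibers}\label{contr}

We now replace $W$ by a Morita equivalent groupoid. Take $C=S^1\times\R$. Let $\Lambda$ act by rotating the circle, through a homomorphism $\R^8\to S^1$ that is injective on $\Lambda$.

Let $B=L/SO(12)$, a contractible manifold on which $\Gamma$ acts freely and properly. Put $N=(B\times Y)/\Gamma$. Choose a smooth map $B/\Gamma\to\T^8=\R^8/\Lambda$ inducing $\theta$. Composing it with $N\to B/\Gamma$, and adding a proper embedding of $N$ in some $\R^m$, we embed $N$ in $\T^8\times\R^m$. Let $T_1$ be an open tubular neighbourhood of $N$.

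Let $E\to T_1$ be the $\Gamma$-covering that extends $B\times Y\to N$. It is a vector bundle over $B\times Y$, so there is an equivariant submersion $\pi:E\to Y$ with contractible fibers. The quotient $\tilde T=E/\Gamma_0$ is the inverse image of $T_1$ in $\tilde U=\R^8\times\R^m$. Put
\[
T=(\tilde T\times C)/\Lambda\ \subset\ U=(\tilde U\times C)/\Lambda,\qquad
H_U=(\tilde U\times\tilde U\times C)/\Lambda .
\]
Since $\Lambda$ acts freely on $C$, the groupoid $H_U$ is the holonomy groupoid of a foliation of $U$ with leaves $\tilde U$. The action on $C$ extends to $\R^8$, so there are compatible diffeomorphisms
\[
U\cong\T^8\times\R^m\times C=\T^9\times\R^{m+1},\qquad T\cong T_1\times C.
\]
Finally, let
\[
X=(T\times\R)\cup(U\times\R^*),
\]
an open subset of $U\times\R$.

\begin{Proposition}\label{H}
There is a Hausdorff Lie groupoid $H$ over $X$ with contractible source fibers such that:
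\begin{enumerate}
\item $H$ is a field of groupoids over $\R$, with $H|_{t\ne0}=H_U\times\R^*$;
\item $A(H)$ is trivial as a vector bundle, of rank $m+8$;
\item for all $y\in K_*(C^*(H_U))$, the classes $y\times\beta_+$ and $y\times\beta_-$ have the same image in $K_{*+1}(C^*(H))$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Pull $W$ back along $\pi$ to a groupoid $\pi^!W$ over $E\times C\times\R$. Its arrows are triples $(x,w,x')$ with $w\in W$ an arrow from a point over $\pi(x')$ to a point over $\pi(x)$. Two copies of $\Gamma$ act on it, by
\[
(x,w,x')\mapsto(\gamma_1x,\ u_{\gamma_1}wu_{\gamma_2}^{-1},\ \gamma_2x').
\]
This action is free and proper, as one sees on the endpoints. The quotient $H_T$ is a Hausdorff Lie groupoid over $T\times\R$, and its pullback to $E\times C\times\R$ is $\pi^!W$.

By \eqref{fibers}, the part of $H_T$ over $t\ne0$ is $(\tilde T\times\tilde T\times C)/\Lambda\times\R^*$, which is $H_U|_T\times\R^*$. Glue $H_T$ to $H_U\times\R^*$ along this common open subgroupoid, and call the result $H$. Two arrows with different endpoints are separated by the range or source map. Two arrows with the same endpoints lie in one of the two open pieces. So $H$ is Hausdorff.

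For $t\ne0$ the source fibers are copies of $\tilde U$. For $t=0$, we use the action of $\gamma_1$ to remove the $\Gamma$-component of $w$. The source fiber is then $\fl\times\pi^{-1}(y)$, where $y$ is the image of the source in $Y$. It is contractible.

Choose an invariant splitting $TE=\ker T\pi\oplus\pi^*TY$. It identifies $A(H_T)$ with the bundle induced by $TE$, which is the restriction of the trivial bundle $A(H_U)$ induced by $T\tilde U$. The transition function over $t\neq0$ is $\mathrm{diag}(1,t^2)$, which is homotopic to the identity. Hence $A(H)$ is trivial.

The open set $T\times\R$ meets every orbit of $H$. So we have a chain of Morita equivalences
\[
H\sim H_T\sim\pi^!W\sim W
\]
over $\R$. Over $\R^*$, each of them is the product of a fixed equivalence with $\R^*$. They induce Morita equivalences of the full $C^*$-algebras and of the ideals over $\R^*$ \cite{MRW}. Statement 3 now follows from \eqref{cross}.
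\end{proof}

Let $\Sigma_\pm=\T^9\times\{0\}\times\{\pm1\}\subset U\times\R^*\subset X$, with the same orientation. Topologically, these two tori are different.

\begin{Lemma}\label{degree}
There is a smooth map $f:X\to S^9$ that has nonzero degree on $\Sigma_+$ and degree zero on $\Sigma_-$.
\end{Lemma}

\begin{proof}
The map $T_1\to\T^8$ factors, up to homotopy, through $B/\Gamma$. By Proposition \ref{gamma}.2, some nonzero class $\nu\in H^9(U;\Z)\cong\Z$ restricts to zero on $T$.

Cover $X$ by the open sets $X_\pm=(T\times\R)\cup(U\times\R_\pm)$, whose intersection is $T\times\R$. By Mayer--Vietoris, some class in $H^9(X;\Z)$ restricts to the pullback of $\nu$ on $X_+$ and to zero on $X_-$. It is induced by a map from $X$ to a finite skeleton of $K(\Z,9)$.

The groups $\pi_i(S^9)$ are finite for $i>9$. Hence, on a finite complex, every class in $H^9(\,\cdot\,;\Z)$ has a nonzero multiple that is induced by a map to $S^9$ \cite{Se}. Apply this to the skeleton.
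\end{proof}

\section{Extension to a closed manifold}\label{closed}

The next result extends a groupoid from an open set to a closed manifold. We let the anchor die out quickly at the boundary, so that the groupoid degenerates there to its own Lie algebroid.

\begin{Proposition}\label{extend}
Let $M$ be a closed manifold, let $X\subset M$ be open, and put $Z=M\setminus X$. Let $H$ be a Hausdorff Lie groupoid over $X$ with $A(H)\cong X\times\R^k$. Then there is a Hausdorff Lie groupoid $G$ over $M$ such that $X$ is invariant, $G|_X=H$, and $G|_Z$ is the bundle of groups $Z\times\R^k$. Moreover $A(G)\cong M\times\R^k$, and over $X$ the two trivializations differ by a positive function.
\end{Proposition}

\begin{proof}
Embed $M$ in a Euclidean space. Let $\Exp$ be the left exponential map of $H$ \cite[\S2]{LR}. It is a diffeomorphism near the zero section, with $r(\Exp(x,u))=x$. Choose a continuous function $\epsilon>0$ on $X$ so small that, for $|u|,|u'|\le\epsilon(x)$, Taylor's formula gives
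\begin{align*}
s(\Exp(x,u))&=y=x+\sigma(x,u)[u],\\
\Exp(x,u)\Exp(y,u')&=\Exp\big(x,\ u+u'+\mu(x,u,u')[u,u']\big),\\
\Exp(x,u)^{-1}&=\Exp\big(y,\ -u+\iota(x,u)[u,u]\big).
\end{align*}
Here $\sigma$ is smooth with values in linear maps, and $\mu,\iota$ are smooth with values in bilinear maps.

Let $C_j$ be a continuous function on $X$ that bounds $1/\epsilon$ and all derivatives of $\sigma,\mu,\iota$ of order at most $j$, taken in a fixed finite atlas of $M$. There is a smooth $\delta\ge0$ on $M$, with zero set $Z$, such that for each $j$ one has $\delta C_j\le1$ outside a compact subset of $X$. Indeed, by a diagonal argument a single continuous function dominates each $C_j$ outside a compact set. One then takes $\delta$ to be a sum of bump functions with sufficiently small coefficients. Put $\rho=e^{-1/\delta}$.

Call a function of $x\in X$ and of parameters $v,w\in\R^k$ \emph{negligible} if it and all its derivatives are $O(\delta(x)^n)$ for every $n$ as $x\to Z$, locally uniformly in $v,w$. Such a function extends smoothly by zero across $Z$. The function $\rho$ is negligible. So is the product of a negligible function with one whose derivatives are each bounded by a power of $1/\delta$.

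Let
\[
O=(Z\times\R^k)\cup\{(x,v): x\in X,\ \rho(x)|v|<\epsilon(x)\}.
\]
This is open in $M\times\R^k$, because $\rho/\epsilon\to0$ at $Z$. Define $G$ by gluing $O$ to $H$ along the open embedding
\[
\psi(x,v)=\Exp(x,\rho(x)v),\qquad x\in X.
\]
The range map $G\to M$ is continuous, and two points in the same fiber lie both in $H$ or both in $O$. So $G$ is a Hausdorff manifold.

It remains to check that the groupoid operations are smooth at $Z$. Put $y=s(\psi(x,v))$. Then $y-x$ is negligible, so the source map is smooth, and it is a submersion at $Z$. Since $\delta$ is smooth on $M$, the difference $\delta(y)-\delta(x)$ is negligible. Hence so are $\delta(y)/\delta(x)-1$ and $1/\delta(y)-1/\delta(x)$. It follows that $q=\rho(y)/\rho(x)$ differs from $1$ by a negligible function. Writing $\rho$ for $\rho(x)$, we have
\begin{align*}
\psi(x,v)\psi(y,w)&=\psi\big(x,\ v+qw+\rho\,\mu(x,\rho v,\rho qw)[v,qw]\big),\\
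\psi(x,v)^{-1}&=\psi\big(y,\ q^{-1}(-v+\rho\,\iota(x,\rho v)[v,v])\big).
\end{align*}
Up to negligible terms, the second arguments are $v+w$ and $-v$. So multiplication and inversion extend smoothly, and over $Z$ they are those of $\R^k$. The chart $O$ contains all units and gives the trivialization of $A(G)$.
\end{proof}

\section{Proof of the main theorem}\label{proof1}

We prove Theorem \ref{main1}. Put $k=m+8$, so that $\dim X=k+3$.

\subsection*{The groupoid}
Combine the map $f$ of Lemma \ref{degree} with a proper embedding of $X$ in $\R^l$, for large $l$. This embeds $X$ in $S^9\times\R^l$. The manifold $X$ is parallelizable and $S^9$ is stably parallelizable, so the normal bundle is trivial, say of rank $j$. Replacing $X$ by $X\times\R^j$ amounts to replacing $m$ by $m+j$ in section \ref{contr}. We may therefore assume that $X$ is an open subset of $S^9\times\R^l$ in which
\begin{equation}\label{classes}
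[\Sigma_+]=d\,[S^9]\ \text{ with } d\ne0,\qquad [\Sigma_-]=0 .
\end{equation}

Identify $\R^l$ with each of countably many disjoint open balls in $S^l$, preserving orientation. This gives disjoint copies $X_1,X_2,\dots$ of $X$ in $M=S^9\times S^l$, each carrying a copy of $H$. In the complement of the closure of their union, choose a countable family of disjoint open coordinate cubes with dense union. Foliate each cube by parallel $k$-planes, and give it the holonomy groupoid of this foliation.

Let $X'$ be the union of the $X_i$ and the cubes. It is dense in $M$; put $Z=M\setminus X'$. Let $G$ be the extension to $M$ given by Proposition \ref{extend}. Statement 1 holds by construction. Statement 2 holds over the union of the cubes and the parts $t\ne0$ of the $X_i$.

\subsection*{The kernel}
We have $A^*(H_U)=\T^9\times\R^{2m+9}$. Let $x_0\in K^1(A^*(H_U))$ be the product of $1\in K^0(\T^9)$ with the Bott generator. Let $x_\pm\in K^0(A^*(H))$ be the image of $x_0\times\beta_\pm$, and put $x=x_+-x_-$.

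By (I1) and (I2), $\Ind(x_\pm)$ is the image of $\Ind(x_0)\times\beta_\pm$. Proposition \ref{H}.3 therefore gives
\begin{equation}\label{zero}
\Ind(x)=0\quad\text{in }K_0(C^*(H)).
\end{equation}

Let $x_i\in K^0(A^*(G)|_{X'})$ be the copy of $x$ over $X_i$, and let $\bar x_i$ be its image in $K^0(A^*(G))=K^0(M\times\R^k)$. By \eqref{zero} and (I1), $\Ind(\bar x_i)=0$.

On the other hand, $\mathrm{ch}(x_\pm)$ is the Thom class of the trivial normal bundle of $\Sigma_\pm$ in $A^*(H)$. By \eqref{classes}, $\mathrm{ch}(\bar x_i)$ is Poincar\'e dual to $\pm d\,[S^9]$, with a sign independent of $i$. So $\bar x_i$ has infinite order. This proves statement 3. The index remains zero in every quotient of $C^*(G)$.

\subsection*{The cokernel}
The group $K^0(M\times\R^k)$ is torsion-free, so all the $\bar x_i$ are equal. Hence, for $i\ge2$, there are classes $\xi_i\in K^1(A^*(G)|_Z)$ with boundary $\partial\xi_i=x_i-x_1$. These boundaries are linearly independent, because the $x_i$ have infinite order and lie in different direct summands.

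By (I1) and \eqref{zero}, $\partial\Ind(\xi_i)=0$. So $\Ind(\xi_i)$ is the restriction to $Z$ of a class $\zeta_i\in K_1(C^*(G))$.

Suppose that $\sum n_i\zeta_i=\Ind(\xi)$ for some $\xi\in K^1(A^*(G))$, in the $K$-theory of any completion between the full and the reduced one. Restriction to $Z$ is defined on every such completion, because $G|_Z$ is commutative. By (I3) we obtain $\sum n_i\xi_i=\xi|_Z$. Applying $\partial$ gives $\sum n_i(x_i-x_1)=0$, so all $n_i$ vanish. This proves statement 4, and completes the proof of Theorem \ref{main1}. \qed

\section{The coarse assembly map}\label{proof2}

We prove Theorem \ref{main2}. In this section $C$ is a point, so that $D=C^*(\Lambda)$.

\subsection*{The space}
Fix a Riemannian distance $d_Y$ on $Y$ and a finite symmetric generating set of $\Gamma$. For $n\ge1$ put
\[
\Omega_n=Y\times(\Lambda/n\Lambda)\times\{-n,\dots,n\},\qquad t_{n,i}=2^{|i|-n}.
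\]
We call the last coordinate the level. Let $\Gamma$ act by $\gamma(y,\lambda,i)=(\gamma y,\lambda+\theta(\gamma),i)$. Give $\Omega_n$ the largest metric for which
\begin{itemize}
\item $d((y,\lambda,i),(y',\lambda,i))\le t_{n,i}^{-2}\,d_Y(y,y')$;
\item $d(x,\gamma x)\le1$ for each generator $\gamma$;
\item $d((y,\lambda,i),(y,\lambda,i+1))\le1$.
\end{itemize}
Let $\Omega$ be the coarse disjoint union of the $\Omega_n$.

A path of length at most $R$ contains at most $R$ steps of the last two kinds, and the generators are Lipschitz on $Y$. So an $R$-ball is covered by boundedly many balls of bounded radius in rescaled copies of $Y$. These copies are uniformly doubling, so $\Omega$ has bounded coarse geometry.

On the two end levels $t=1$, and the copies of $Y$ have bounded diameter. Thus there are coarse maps $j_\pm$ from the union of the flat tori $\R^8/n\Lambda$ to the levels $\pm n$. Let $z$ be the $K$-homology class of the Dirac operator on this union, and put
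\[
x=(j_+)_*z-(j_-)_*z\in KX_0(\Omega).
\]

\begin{Lemma}
The class $x$ has infinite order.
\end{Lemma}

\begin{proof}
Fix $R$ large enough that $x$ is defined at scale $R$. For large $n$, the finite complex $P=P_R(\Omega'\cap\Omega_n)$ is a union of components of $P_R(\Omega')$. By the Chern character, it suffices to show that the two end tori define different classes in $H_8(P;\Q)$ for all large $n$.

For large $n$, the $\Lambda/n\Lambda$-coordinates of adjacent vertices of $P$ differ by a unique short element of $\Lambda$. These elements form a $\Lambda$-valued cocycle, and so define a map $h:P\to\T^8$. It has degree $\pm n^8$ on each end torus.

Let $P_\pm$ be the full subcomplexes on the levels with $\pm i\ge-R$. They cover $P$. On their intersection $P_0$, the numbers $t_{n,i}$ tend to zero uniformly as $n\to\infty$. For adjacent vertices of $P_0$, with $Y$-coordinates $y$ and $y'$, there is a $\gamma\in\Gamma$ of length at most $R$ such that $\theta(\gamma)$ is the short element above and
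\[
d_Y(y,\gamma y')\le C_R\,4^{-n}.
\]
Since $\Gamma$ acts freely on the compact manifold $Y$, for large $n$ this $\gamma$ is unique, and these elements form a $\Gamma$-valued cocycle on $P_0$. So $h|_{P_0}$ factors, up to homotopy, through the classifying space of $\Gamma$.

By Proposition \ref{gamma}.2, the pullback $h^*\nu$ of a generator $\nu\in H^8(\T^8;\Q)$ vanishes on $P_0$. By Mayer--Vietoris, some class in $H^8(P;\Q)$ equals $h^*\nu$ on $P_+$ and zero on $P_-$. It distinguishes the two tori.
\end{proof}

\begin{Lemma}
One has $\mu(x)=0$ in $K_0(\Cm(\Omega))$.
\end{Lemma}

\begin{proof}
We define the Roe algebra on $L^2(\Omega)$. Let $W_I$ be the part of $W$ over $0\le t\le1$. An element $a\in C_c(W_I)$ acts on the level $(n,i)$ through its value at $t_{n,i}$ in $\K(L^2(Y))\otimes C^*(\Lambda)$, with $\Lambda$ acting on $\ell^2(\Lambda/n\Lambda)$ by translation. The resulting operator $\Phi(a)$ is locally compact, and its propagation is bounded in terms of the support of $a$.

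On operators of bounded propagation, the maximal norm is at most a constant times the operator norm \cite{GWY}. So $\Phi$ is continuous for the inductive limit topology. By Renault's disintegration theorem \cite{Re}, it extends to a $^*$-homomorphism
\[
\Phi:C^*(W_I)\to\Cm(\Omega).
\]

The action of $\Gamma$ on $\Omega$ gives a homomorphism $\mathcal U$ from $C^*(\Gamma)$ to the multipliers of $\Cm(\Omega)$, with $\Phi(ab)=\Phi(a)\mathcal U(b)$ for $b\in C^*(\Gamma)$. By Proposition \ref{kazhdan}, there is a $^*$-homomorphism $\psi:C^*(\Lambda)\to\Cm(\Omega)$ with
\begin{equation}\label{psi}
\psi(u_{\theta(\gamma)})=\Phi(pu_\gamma)=\Phi(k_\kappa)\,\mathcal U(pu_\gamma)
\end{equation}
for \emph{every} $\kappa$ of integral one and sufficiently small support.

Let $V$ be the partial isometry that raises the level by one and is zero on the top levels. It has propagation one and commutes with $\mathcal U$. Write $V=V_-+V_+$, where $V_-$ acts on the levels $i<0$ and $V_+$ on the levels $i\ge0$. In one step $t^2$ is multiplied by $4^{\pm1}$. Hence
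\[
V_\pm\Phi(k_\kappa)=\Phi(k_{\kappa_\pm})V_\pm ,
\]
where $\kappa_\pm$ is a dilate of $\kappa$ with integral one. Since \eqref{psi} does not depend on $\kappa$, the operator $V$ commutes with the image of $\psi$.

Let $q_\pm$ be the projections onto the top and bottom levels. They commute with the image of $\psi$, and $V^*V=1-q_+$, $VV^*=1-q_-$. So $(1-q_+)\psi$ and $(1-q_-)\psi$ induce the same map in $K$-theory. Subtracting from $\psi_*$ gives
\[
(q_+\psi)_*=(q_-\psi)_*.
\]

On the end levels, $\Phi$ factors through the fiber at $t=1$. Therefore $q_\pm\psi(u_\lambda)$ is $e$ tensored with translation by $\lambda$ on these levels. Let $y\in K_0(C^*(\Lambda))$ be the equivariant index of the Dirac operator on $\R^8$. It is given by a parametrix of finite propagation, and this parametrix descends to each torus $\R^8/n\Lambda$. Hence $\mu((j_\pm)_*z)=(q_\pm\psi)_*y$, and so $\mu(x)=0$.
\end{proof}

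The two lemmas prove Theorem \ref{main2}.

\section{Comments}

\begin{remark}
Since the base of $G$ is compact, the class $\bar x_1$ of section \ref{proof1} is the symbol class of an elliptic pseudodifferential operator on $G$; see \cite{MP}. This operator has index zero in $K_0(C^*(G))$, although the Chern character of its symbol is nonzero. Thus the index theorem envisaged in \cite{LR} cannot recover all characteristic numbers of the symbol, even when the source fibers are contractible.
\end{remark}

\begin{remark}
By Theorem \ref{main1}.2, two local bisections of $G$ that induce the same map of the base agree on a dense set, and hence everywhere. As $G$ is source-connected, it is the holonomy groupoid, in the sense of Debord \cite{De}, of the singular foliation defined by its anchor.
\end{remark}

\begin{remark}
The groupoid $W$ is Hausdorff because the tangent groupoid separates the graphs of the elements of $\Gamma_0$ as $t\to0$. This forces the anchor to drop rank at $t=0$. The construction therefore gives no regular foliation of a closed manifold, and no discrete group, for which the strong Novikov conjecture fails.
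\end{remark}

\end{document}
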